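\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{{\rm i}}
\newcommand{\rme}{{\rm e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cc}{{\rm c}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Adiabatic theorem and Born--Oppenheimer dynamics\\ for the Hartree electron gas}
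\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Slowly driven electrons remain in their ground state when this state is protected by a spectral gap. We prove that the same is true in a metal, where there is no gap. The model is the time-dependent Hartree equation for the three-dimensional electron gas at zero temperature, with Coulomb interaction. For external charges of any size, and at any density, the state follows the instantaneous self-consistent ground state in the adiabatic limit. No spectral assumption is made. As a consequence, heavy classical nuclei coupled to the gas move according to the Born--Oppenheimer dynamics.
\end{abstract}

\section{Introduction}

The adiabatic approximation underlies much of the theory of electrons in matter. If the external charges move on a long time scale $1/\eps$, the electrons are expected to stay, as $\eps\to0$, in the ground state of the instantaneous configuration. This principle is used to switch on an impurity in many-body theory. It is also the content of the Born--Oppenheimer approximation, in which nuclei move on the ground state energy surface. The classical proofs \cite{Kato,ASY} need a gap above the ground state. In a metal the Fermi level lies in the continuous spectrum, and electron--hole pairs can be created at arbitrarily small cost. The approximation is nevertheless used for metals, on the strength of perturbative arguments such as Migdal's \cite{Migdal}.

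\medskip

Rigorous results approach this situation from two sides. For \emph{linear} equations, no gap is needed if one follows a regular eigenprojector of finite rank \cite{AE,Bornemann,Teufel}, and independent fermions in a continuum can be treated by scattering theory \cite{AEGSS,CDP}. For \emph{nonlinear} equations, adiabatic theorems are available for discrete eigenvalues \cite{BS,Sparber,GG,FJ}. The work closest to ours is that of Canc\`es and Stoltz \cite{CS}, who constructed the Hartree dynamics of an insulating crystal with a defect and studied the adiabatic limit of its linear response. For the homogeneous gas, the energy space was identified by Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Lewin and Sabin \cite{LS1,LS2} constructed the dynamics for short-range interactions and proved, in two dimensions, the dispersion of small perturbations. With Coulomb forces, the linearized equation has undamped plasma oscillations \cite{NY}, and small static defects are known to be screened at positive temperature \cite{Levitt}. To our knowledge, no adiabatic theorem has been proved for a self-consistent metal.

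We prove one here, for the Coulomb gas and arbitrarily large external charges. The difficulty is visible on the energy $e(t)$ in excess of the ground state energy. The energy balance only gives $\dot e\leq C\sqrt e$, which allows $e$ to leave the value $0$. We show that the \emph{time average} of the excess electric field is of order $e$ rather than $\sqrt e$, so that $\dot e\leq Ce$ in the limit.

The scheme combines the relative energy method \cite{Dafermos} with the commutator equation of adiabatic theory \cite{Kato,ASY}, regularized as in \cite{AE,Teufel}. The main new ingredients are a bound on the nonlinear term which is uniform in the regularization, and a gauge transformation which removes the long plasma waves. The first rests on the Schatten class resolvent estimate of Frank and Sabin \cite{FS}.

\section{Statement of the results}

\subsection{Spectral structure of the electron gas}

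We work in $L^2(\R^3)$, set $p=-\ri\nabla$, and fix a Fermi energy $\mu>0$. The Schatten classes are denoted by $\gS^r$. For a real potential $V\in H^2(\R^3)$, let
\[
h_V=p^2-\mu+V,\qquad P_V=\1(h_V<0),\qquad P_V^\perp=1-P_V .
\]
The essential spectrum of $h_V$ is $[-\mu,\infty)$, so there is no gap at $0$. Since $V\in L^2(\R^3)$, the operator $h_V$ has no eigenvalue in $(-\mu,\infty)$, by a theorem of Koch and Tataru \cite{KT}. The free Fermi sea $P_0$ has density $n_0=\mu^{3/2}/(6\pi^2)$, which is compensated by a uniform background.

A \emph{state} is an operator $0\leq\gamma\leq1$. Its energy relative to $P_V$ is
\[
T_V(\gamma)=\tr\,|h_V|^{1/2}\big(P_V^\perp\gamma P_V^\perp+P_V(1-\gamma)P_V\big)|h_V|^{1/2}\in[0,\infty].
\]
This functional is affine, and lower semicontinuous for the weak operator topology. From $\gamma^2\leq\gamma$ one gets
\begin{equation}\label{eq:HS}
\big\||h_V|^{1/2}(\gamma-P_V)\big\|_{\gS^2}^2\leq T_V(\gamma).
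\end{equation}
Let $\cK$ be the set of states with $T_0(\gamma)<\infty$. The Lieb--Thirring inequality at positive density \cite{FLLS} states that each $\gamma\in\cK$ is locally trace class, and that its density $n_\gamma=n_0+\rho_\gamma$ satisfies
\begin{equation}\label{eq:LT}
T_0(\gamma)\geq c\int\min\big(|\rho_\gamma|^2,|\rho_\gamma|^{5/3}\big),\qquad c=c(\mu)>0 .
\end{equation}

Let $\|f\|_\cc^2=4\pi\int|\hat f(k)|^2|k|^{-2}dk$ be the Coulomb norm. Charges and potentials belong to the spaces of real functions
\[
\cN=\{f\in L^2:\ \|f\|_\cc<\infty\},\qquad \cX=\{V\in L^6:\ \nabla V\in H^1\}\subset L^\infty,
\]
with their natural norms. For $f\in\cN$, we write $V=|x|^{-1}*f$ for the solution in $\cX$ of $-\Delta V=4\pi f$. Then $\|\nabla V\|_{L^2}^2=4\pi\|f\|_\cc^2$. The pairing between $\cX$ and $\cN$ is written as an integral. In the presence of an external charge $\nu\in\cN$, the Hartree energy and the ground state energy are
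\[
\cE_\nu(\gamma)=T_0(\gamma)+\tfrac12\|\rho_\gamma-\nu\|_\cc^2,\qquad E(\nu)=\inf_{\cK}\cE_\nu .
\]

\begin{proposition}[Ground state]\label{prop:static}
For each $\nu\in\cN$, the energy $\cE_\nu$ has a unique minimizer $\gamma_\nu$. Its potential $V_\nu=|x|^{-1}*(\rho_{\gamma_\nu}-\nu)$ belongs to $H^2$, one has $\gamma_\nu=P_{V_\nu}$, and
\begin{equation}\label{eq:excess}
\cE_\nu(\gamma)-E(\nu)=T_{V_\nu}(\gamma)+\tfrac12\|\rho_\gamma-\rho_{\gamma_\nu}\|_\cc^2\qquad(\gamma\in\cK).
\end{equation}
The map $\nu\mapsto V_\nu$ is continuous from $\cN$ to $L^2$, it sends bounded sets to bounded sets of $H^2$, and $\|\nabla(V_\nu-V_{\nu'})\|_{L^2}\leq C\|\nu-\nu'\|_\cc$. The function $E$ is differentiable, with derivative $-V_\nu$.
\end{proposition}

\subsection{Slow evolution}

Fix $\tau>0$. In the macroscopic time $t\in[0,\tau]$, the Hartree equation reads
\begin{equation}\label{eq:Hartree}
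\ri\eps\,\dot\gamma(t)=[h_0+V(t),\gamma(t)],\qquad V(t)=|x|^{-1}*\big(\rho_{\gamma(t)}-\nu(t)\big).
\end{equation}

\begin{definition}\label{def:sol}
Let $\nu\in C^1([0,\tau];\cN)$. A solution of \eqref{eq:Hartree} is a family $\gamma(t)\in\cK$ of bounded energy such that $V(t)$ is weakly continuous in $\cX$, $\gamma(t)=U(t)\gamma(0)U(t)^*$ with $U$ the unitary propagator of $\eps^{-1}(h_0+V(t))$, and
\begin{equation}\label{eq:balance}
\cE_{\nu(t)}(\gamma(t))\leq\cE_{\nu(0)}(\gamma(0))-\int_0^t\!\!\int V\dot\nu\qquad(0\leq t\leq\tau).
\end{equation}
\end{definition}

The charge $\nu(t)$ may be prescribed. It may also be carried by classical nuclei.

\begin{assumption}[Extended nuclei]\label{ass:nuclei}
For $R=(R_1,\dots,R_N)\in\R^{3N}$, the nuclear charge is $\nu_R=\sum_i\nu_i(\cdot-R_i)$, with real profiles $\nu_i\in L^1\cap H^2$.
\end{assumption}

The map $R\mapsto\nu_R\in\cN$ is then $C^2$ with bounded derivatives. Nuclei of mass $\eps^{-2}$ obey the Ehrenfest dynamics, which consists of \eqref{eq:Hartree} with $\nu(t)=\nu_{R(t)}$ and of Newton's equation
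\begin{equation}\label{eq:Newton}
\ddot R(t)=\int V(t)\,\nabla_R\nu_{R(t)} .
\end{equation}
In this case \eqref{eq:balance} says that $\frac12|\dot R|^2+\cE_{\nu_R}(\gamma)$ does not exceed its initial value.

\begin{proposition}[Existence]\label{prop:exist}
For every $\eps>0$ and all initial data of finite energy, equation \eqref{eq:Hartree} with prescribed $\nu\in C^1([0,\tau];\cN)$ has a solution on $[0,\tau]$. So does the system \eqref{eq:Hartree}, \eqref{eq:Newton}, under Assumption~\ref{ass:nuclei}.
\end{proposition}

We do not prove uniqueness. The results below hold for all solutions.

\subsection{Main results}

\begin{theorem}[Adiabatic theorem]\label{thm:main}
Let $\nu^\eps\to\nu$ in $C^1([0,\tau];\cN)$ as $\eps\to0$, and let $\gamma^\eps$ be solutions of \eqref{eq:Hartree} with charges $\nu^\eps$. Suppose that
\[
e_0:=\limsup_{\eps\to0}\Big(\cE_{\nu(0)}(\gamma^\eps(0))-E(\nu(0))\Big)\leq1 .
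\]
Then, with a constant $C$ depending only on $\mu$ and on the path $\nu$,
\[
\limsup_{\eps\to0}\ \sup_{0\leq t\leq\tau}\Big(\cE_{\nu(t)}(\gamma^\eps(t))-E(\nu(t))\Big)\leq Ce_0 .
\]
In particular, if $\gamma^\eps(0)=\gamma_{\nu(0)}$, then uniformly on $[0,\tau]$
\[
\big\||h_{V_{\nu(t)}}|^{1/2}(\gamma^\eps(t)-\gamma_{\nu(t)})\big\|_{\gS^2}+\|\rho_{\gamma^\eps(t)}-\rho_{\gamma_{\nu(t)}}\|_\cc\longrightarrow0 .
\]
\end{theorem}

It follows that $\gamma^\eps(t)\to\gamma_{\nu(t)}$ strongly for each $t$. There is no condition on the path beyond its regularity. Bound states of the mean-field Hamiltonian may cross, appear, or be absorbed in the continuum.

\begin{theorem}[Born--Oppenheimer dynamics]\label{thm:BO}
Let Assumption~\ref{ass:nuclei} hold. Let $(\gamma^\eps,R^\eps)$ solve \eqref{eq:Hartree}, \eqref{eq:Newton} with $R^\eps(0)=R^0$, $\dot R^\eps(0)=v^0$ and $\cE_{\nu_{R^0}}(\gamma^\eps(0))\to E(\nu_{R^0})$. Then $R^\eps$ converges in $C^2([0,\tau])$ to the unique solution of
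\[
\ddot R=-\nabla_R\,E(\nu_R),\qquad R(0)=R^0,\quad \dot R(0)=v^0,
\]
and $\gamma^\eps(t)\to\gamma_{\nu_{R(t)}}$ as in Theorem~\ref{thm:main}.
\end{theorem}

The proof has four parts:
\begin{enumerate}[(i)]
\item we compare the energies relative to different Fermi seas (Section~\ref{sec:energy});
\item we solve a regularized commutator equation, and bound the nonlinear term that it generates (Section~\ref{sec:comm});
\item we estimate the current and the stress by the excess energy (Section~\ref{sec:local}). The balance of momentum then shows that the excess potential is square integrable in a suitable gauge (Section~\ref{sec:gauge}). Propositions~\ref{prop:static} and~\ref{prop:exist} follow at this stage (Section~\ref{sec:props});
\item we average the equation over the fast time and obtain a closed differential inequality (Section~\ref{sec:limit}).
\end{enumerate}

\section{Proof of the results}

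In the lemmas below, $V$ ranges over a set $\cW$ of real potentials which is bounded in $H^2$ and compact in $L^2$. Constants depend only on $\mu$ and $\cW$, unless stated otherwise. We write $h=h_V$, $P=P_V$, $q=\gamma-P$, $\1_\alpha=\1(h\in\alpha)$, and
\[
G_n^\pm=\1(1/n\leq\pm h\leq n),\qquad G_n=G_n^++G_n^-,\qquad J_\sigma=\1(|h|\leq\sigma).
\]
We also set $\av p=(1+p^2)^{1/2}$, $\av h=1+|h|$, and $p_0=1$, so that $p_a$ is defined for $0\leq a\leq3$. The norms $\|\av h^{s/2}f\|_{L^2}$ and $\|f\|_{H^s}$ are equivalent for $0\leq s\leq4$, and $\|g\av p^{-2}\|_{\gS^2}=C\|g\|_{L^2}$. Hence, for bounded $\alpha$,
\begin{equation}\label{eq:basicHS}
\|g\,p_a\1_\alpha\|_{\gS^2}\leq C_\alpha\|g\|_{L^2},\qquad \|g\,p_aP\|_{\gS^2}\leq C\|g\|_{L^2}.
\end{equation}

\subsection{Change of the reference Fermi sea}\label{sec:energy}

\paragraph{Properties of the density.}
Let $L=\1(p^2\leq2\mu)$ and $\gamma\in\cK$. Then $\|\av pL^\perp\gamma^{1/2}\|_{\gS^2}^2\leq CT_0(\gamma)$. In particular $\av p\gamma^{1/2}$ is bounded, and $\zeta p_a\gamma^{1/2}\in\gS^2$ for every bounded $\zeta$ of compact support. Since $\gamma\leq2L+2L^\perp\gamma L^\perp$ and $H^1\subset L^4$, the density $n_\gamma$ is at most a constant plus a function of $L^2$ norm $\leq CT_0(\gamma)$. Together with \eqref{eq:LT}, this gives
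\begin{equation}\label{eq:rhoL2}
\|\rho_\gamma\|_{L^2}\leq C\big(T_0(\gamma)^{1/2}+T_0(\gamma)\big).
\end{equation}
If $\gamma_l\to\gamma$ weakly with $T_0(\gamma_l)$ bounded, then
\begin{equation}\label{eq:weak}
\rho_{\gamma_l}\rightharpoonup\rho_\gamma\quad\text{in }L^2 .
\end{equation}
Indeed, $\int\zeta^2n_\gamma=\|\zeta\gamma^{1/2}\|^2_{\gS^2}$. The quantity $\|\zeta\1(|p|\leq K)\gamma^{1/2}\|_{\gS^2}$ is weakly continuous in $\gamma$, and $\|\1(|p|>K)\gamma^{1/2}\|^2_{\gS^2}\leq T_0(\gamma)/(K^2-\mu)$ for $K^2>\mu$.

The next lemma is a variant of the variational characterization of $P_V$ in \cite{FLLS}.

\begin{lemma}\label{lem:change}
One has $P\in\cK$. A state satisfies $T_V(\gamma)<\infty$ if and only if $\gamma\in\cK$, and then
\begin{equation}\label{eq:change}
T_0(\gamma)+\int V\rho_\gamma=T_0(P)+\int V\rho_P+T_V(\gamma),\qquad T_0(\gamma)\leq C(1+T_V(\gamma)).
\end{equation}
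Moreover, for $W\in L^2\cap L^\infty$,
\begin{equation}\label{eq:pairing}
\int W(\rho_\gamma-\rho_P)=\lim_{n\to\infty}\tr(G_nWG_n\,q).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cF(\gamma)=T_0(\gamma)+\int V\rho_\gamma$ on $\cK$, and $\cF=\infty$ elsewhere. By \eqref{eq:LT}, $\cF\geq\frac12T_0-C$. By \eqref{eq:weak}, $\cF$ is weakly lower semicontinuous, and it attains its minimum. If $\gamma\in\cK$, $\gamma+S$ is a state and $\av pS\av p\in\gS^1$, then
\begin{equation}\label{eq:affine}
\cF(\gamma+S)=\cF(\gamma)+\tr(hS),
\end{equation}
the trace being taken in the form sense. Let $\hat q=P^\perp qP^\perp-PqP\geq0$, and let $\pi\leq G_n$ be a finite rank projector commuting with $P$.

Take $\gamma\in\cK$ and $0<\theta<1$. Set $B=\theta|h|^{1/2}\pi|h|^{1/2}$, and define $\Gamma=|h|^{-1/2}(|h|-B)^{1/2}$ on $\Ran G_n$ and $\Gamma=1$ on its orthogonal complement. Then $\Gamma$ commutes with $P$, and
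\[
\Gamma\Gamma^*=1-\theta\pi,\qquad \Gamma^*|h|\Gamma=|h|-B .
\]
Also $\Gamma-1\in\gS^1$, by the holomorphic functional calculus on $\Ran G_n$. Since $-P\leq q\leq P^\perp$, the operator $P+\Gamma q\Gamma^*$ is a state. As $\av pq$ is bounded, \eqref{eq:affine} applies and gives
\[
\min\cF\leq\cF(P+\Gamma q\Gamma^*)=\cF(\gamma)-\tr(B\hat q).
\]
Letting $\theta\to1$, $\pi\uparrow G_n$ and $n\to\infty$, we find $\cF(\gamma)\geq\min\cF+T_V(\gamma)$. By \eqref{eq:HS} and $\ker h=\{0\}$, the minimizer is $P$.

Conversely, let $T_V(\gamma)<\infty$. The states $P+\pi q\pi$ converge weakly to $\gamma$ when $\pi\uparrow G_n$ and then $n\to\infty$. In the same limit,
\[
\cF(P+\pi q\pi)-\cF(P)=\tr(|h|\pi\hat q\pi)\longrightarrow T_V(\gamma),
\]
because $G_n\hat qG_n\in\gS^1$. Lower semicontinuity proves the identity in \eqref{eq:change}, and the inequality follows from $\cF(P)\leq\cF(P_0)=0$. Finally, \eqref{eq:weak} applied to these approximations gives \eqref{eq:pairing}, since $WG_n$ and $G_nq$ are Hilbert--Schmidt.
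\end{proof}

\subsection{The commutator equation at the Fermi level}\label{sec:comm}

We call \emph{observable} a symmetric form
\[
Y=\sum_{a,b=0}^3p_a\,g_{ab}\,p_b,\qquad g_{ab}\in L^2\cap L^\infty,
\]
and set $|Y|_r=\sum_{a,b}(\|g_{ab}\|_{L^2}+\|g_{ab}\|_{L^r})$. It is \emph{of first order} if $g_{ab}=0$ for $a\neq0$, and \emph{local} if its coefficients have compact support. Let $\sigma_0=\mu/2$ and $I_0=[-\sigma_0,\sigma_0]$.

\paragraph{Bounds on spectral projectors.}
We use two published estimates. Frank and Sabin \cite{FS} proved that, in $\R^3$ and for $z\notin[0,\infty)$,
\begin{equation}\label{eq:FS}
\|u(p^2-z)^{-1}v\|_{\gS^4}\leq C|z|^{-1/4}\|u\|_{L^4}\|v\|_{L^4}.
\end{equation}
Ionescu and Schlag \cite{IS} proved that, for real $V\in L^2(\R^3)$, the resolvent of $p^2+V$ is uniformly bounded from $L^{4/3}$ to $L^4$ above and below any compact interval of $(0,\infty)$ free of eigenvalues. In view of \cite{KT},
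\begin{equation}\label{eq:LAP}
\|(h-z)^{-1}\|_{L^{4/3}\to L^4}\leq C\qquad({\rm Re}\,z\in I_0,\ 0<|{\rm Im}\,z|\leq1).
\end{equation}
By the resolvent identity, changing $V$ by at most $1/(2C)$ in $L^2$ at most doubles this bound. It is therefore uniform on the compact set $\cW$.

\begin{lemma}\label{lem:restriction}
For every interval $I\subset I_0$, every $u\in L^4\cap L^\infty$ and $0\leq a\leq3$,
\[
\|u\,p_a\1_I\|_{\gS^8}\leq C|I|^{1/2}\|u\|_{L^4},\qquad \|p_a\1_I\|_{L^2\to L^\infty}\leq C|I|^{1/2}.
\]
In particular $\|g\,p_a\1_I\|_{\gS^2}\leq C|I|^{1/2}\|g\|_{L^2}$.
\end{lemma}

\begin{proof}
With $r=(h-z)^{-1}$ and $r_0=(h_0-z)^{-1}$, one has $r=r_0-r_0Vr_0+r_0VrVr_0$. Factor $V$ into two functions of $L^4$. Then \eqref{eq:FS} and \eqref{eq:LAP} give $\|ur\bar u\|_{\gS^4}\leq C\|u\|_{L^4}^2$. By Stone's formula, $\|u\1_I\bar u\|_{\gS^4}\leq C|I|\|u\|^2_{L^4}$. This is the first bound for $a=0$, and it implies $\|\1_I\|_{L^2\to L^4}\leq C|I|^{1/2}$. Next,
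\[
p_a\1_I=p_a\av p^{-2}\big((1+\mu-V)\1_I+\1_Ih\big),
\]
and $p_a\av p^{-2}$ is the convolution with a kernel in $L^1\cap L^{4/3}$. Writing it as an integral of translations gives the first bound for all $a$. H\"older's inequality gives the second.
\end{proof}

\paragraph{The regularized solution.}
Left and right multiplication by $h$ are commuting self-adjoint operators on $\gS^2$. We denote them by $\lambda$ and $\lambda'$. For an observable $Y$, bounded intervals $\alpha,\beta$, and $\eta>0$, set
\begin{equation}\label{eq:A}
A_\eta(Y)=\frac{1}{\eta-\ri(\lambda-\lambda')}\,\1_\alpha Y\1_\beta=\int_0^\infty\rme^{-\eta s}\,\rme^{\ri sh}\1_\alpha Y\1_\beta\,\rme^{-\ri sh}\,ds\in\gS^2 .
\end{equation}
This operator solves
\begin{equation}\label{eq:commutator}
\ri[h,A_\eta(Y)]=\eta A_\eta(Y)-\1_\alpha Y\1_\beta .
\end{equation}
The pair $(\alpha,\beta)$ is called \emph{admissible} if both intervals are at positive distance from $0$ and one of the following holds:
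\begin{enumerate}[(a)]
\item $\alpha$ and $\beta$ are contained in $I_0$;
\item $\alpha$ and $\beta$ lie on opposite sides of $0$, and one of them does not meet $I_0$.
\end{enumerate}

\begin{lemma}\label{lem:key}
Uniformly in $\eta>0$ and in admissible pairs, $\|A_\eta(Y)\|\leq C|Y|_2$ for every observable $Y$. With the same uniformity, if $W\in L^2\cap L^\infty$ is real, $Y$ is of first order and $\gamma\in\cK$, then
\begin{equation}\label{eq:key}
\big|\tr\big([A_\eta(W),Y]\,q\big)\big|\leq C\,\|W\|_{L^2}\,|Y|_3\,T_V(\gamma)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The operator norm.} By Lemma~\ref{lem:restriction} and Kato's smoothness criterion \cite[Theorem~XIII.25]{RS},
\[
\int_\R\|u\,p_a\rme^{-\ri sh}J_{\sigma_0}f\|_{L^2}^2\,ds\leq C\|u\|_{L^4}^2\|f\|_{L^2}^2 .
\]
In case (a), factor each $g_{ab}$ into two functions of modulus $|g_{ab}|^{1/2}$, and apply the Cauchy--Schwarz inequality to the integral in \eqref{eq:A}. In case (b),
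\begin{equation}\label{eq:far}
|\lambda-\lambda'|\geq c\,(1+|\lambda|+|\lambda'|)\quad\text{on }\alpha\times\beta,
\end{equation}
and one of $\1_\alpha,\1_\beta$ is dominated by $P$. Hence $\|A_\eta(Y)\|_{\gS^2}\leq C\|\av h^{-1}YP\|_{\gS^2}\leq C|Y|_2$.

\emph{Reduction of \eqref{eq:key}.} Let $A=A_\eta(W)$ and $B=AY$. The operator $B$ is trace class by \eqref{eq:basicHS}. The adjoint $A^*$ is of the same form as $A$, with $\alpha$ and $\beta$ exchanged. It is thus enough to bound $\tr(Bq)$. We normalize $\|W\|_{L^2}=|Y|_3=1$ and claim that
\begin{equation}\label{eq:claim}
\|B\|_{\gS^2}\leq C,\qquad \|J_\sigma BJ_\sigma\|_{\gS^2}\leq C\sigma^{3/4}\quad(0<\sigma\leq\sigma_0).
\end{equation}
Assume this. Let $\sigma_k=2^{-k}\sigma_0$, $\Pi_k=J_{\sigma_k}$ for $k\geq0$, $\Pi_{-1}=1$, and $\Delta_k=\Pi_k-\Pi_{k+1}$. Since $\Pi_kB=0$ for large $k$,
\[
B=\sum_{k\geq-1}\big(\Delta_kB\Pi_k+\Pi_{k+1}B\Delta_k\big)
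\]
is a finite sum. By \eqref{eq:HS}, $\|\Delta_kq\|_{\gS^2}\leq\sigma_{k+1}^{-1/2}T_V(\gamma)^{1/2}$. Therefore
\[
|\tr(Bq)|\leq C\Big(1+\sum_{k\geq0}\sigma_k^{1/4}\Big)T_V(\gamma)^{1/2},
\]
which is \eqref{eq:key}.

\emph{Proof of \eqref{eq:claim} in case (b).} By \eqref{eq:far}, $\|A\av h\|_{\gS^2}\leq C\|WP\|_{\gS^2}\leq C$. By Sobolev's inequality, $\|Y\av h^{-1}\|\leq C$. This bounds $\|B\|_{\gS^2}$. Lemma~\ref{lem:restriction} gives
\[
\|J_\sigma BJ_\sigma\|_{\gS^2}\leq C\|J_\sigma W\|_{\gS^2}\|YJ_\sigma\|\leq C\sigma .
\]

\emph{Proof of \eqref{eq:claim} in case (a).} First, $\|B\|_{\gS^2}\leq\|A\|\,\|YJ_{\sigma_0}\|_{\gS^2}\leq C$. For the second bound, consider one term $g\,p_b$ of $Y$. Write $W=u\tilde u$ and $g=\tilde vv$, with $|u|=|\tilde u|$ and $|v|=|\tilde v|$. These four functions have $L^4$ norm at most $1$. For ${\rm Im}\,z>0$, let
\[
F(z)=\tilde u\,\1_\beta(h-z)^{-1}\tilde v .
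\]
Partition $[-\sigma,\sigma]$ into intervals $I$, and choose points $x_I\in I$. The multiplier in \eqref{eq:A} is uniformly continuous. As the mesh tends to zero, $J_\sigma Ag\,p_bJ_\sigma$ is therefore the limit in $\gS^2$ of
\[
-\ri\sum_I(\1_{I\cap\alpha}u)\,F(x_I+\ri\eta)\,(v\,p_bJ_\sigma).
\]
The terms of this sum are orthogonal in $\gS^2$. H\"older's inequality with exponents $(8,4,8)$ and Lemma~\ref{lem:restriction} yield
\begin{equation}\label{eq:Riemann}
\|J_\sigma Ag\,p_bJ_\sigma\|_{\gS^2}^2\leq C\sigma\int_{-\sigma}^{\sigma}\|F(x+\ri\eta)\|_{\gS^4}^2\,dx\leq C\sigma^{3/2}\,\|F(\cdot+\ri\eta)\|^2_{L^4(\R;\gS^4)}.
\end{equation}

It remains to bound the last norm uniformly in $\eta$. We use the classical argument of M.~Riesz for conjugate functions. By Lemma~\ref{lem:restriction}, $\|\tilde u\1_{I\cap\beta}\tilde v\|_{\gS^4}\leq C|I|$. Since $\gS^4$ is reflexive, it follows that
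\[
F(z)=\int_{I_0}\frac{D(x)}{x-z}\,dx\qquad\text{with }\|D(x)\|_{\gS^4}\leq C .
\]
By linearity we may suppose that $D(x)$ is self-adjoint. Write $F(\cdot+\ri\eta)=F_1+\ri F_2$ with $F_1,F_2$ self-adjoint, and let $N_1,N_2<\infty$ be their norms in $L^4(\R;\gS^4)$. The function $F_2/\pi$ is the Poisson integral of $D$, so $N_2\leq C$. The function $\tr F(z)^4$ is holomorphic in the upper half-plane and is $O(|z|^{-4})$ at infinity. Its integral over $\R+\ri\eta$ thus vanishes. Expanding the fourth power and using H\"older's inequality, we get $N_1^4\leq(N_1+N_2)^4-N_1^4$. Hence $N_1\leq6N_2$, and \eqref{eq:Riemann} gives \eqref{eq:claim}.
\end{proof}

\subsection{Local observables and the static response}\label{sec:local}

For a local observable $Y$ and a state $\gamma=\sum_k|f_k\rangle\langle f_k|\in\cK$, set $\av Y_\gamma=\sum_k\langle f_k,Yf_k\rangle$. Since $\zeta p_a\gamma^{1/2}\in\gS^2$, the sum converges absolutely and does not depend on the decomposition of $\gamma$. The static susceptibility of an observable is the increasing limit
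\[
\chi(Y)=\lim_{n\to\infty}\chi_n(Y),\qquad \chi_n(Y)=\big\|(\lambda-\lambda')^{-1/2}\,G_n^+YG_n^-\big\|_{\gS^2}^2<\infty .
\]

\begin{lemma}\label{lem:local}
For every local observable $Y$ and every $\gamma\in\cK$,
\[
\chi(Y)\leq C|Y|_\infty^2,\qquad |\av Y_\gamma-\av Y_P|\leq C|Y|_\infty\big(T_V(\gamma)^{1/2}+T_V(\gamma)\big).
\]
\end{lemma}

\begin{proof}
Let $|Y|_\infty=1$ and $T=T_V(\gamma)$. For bounded $\zeta$ of compact support, the operators $\zeta p_a\1(h\leq1)$ and $\av h^{1/2}\1(h>1)\gamma^{1/2}$ are Hilbert--Schmidt. Hence $\zeta p_aG_n\gamma^{1/2}\to\zeta p_a\gamma^{1/2}$ in $\gS^2$, and likewise for $P$. Consequently
\begin{equation}\label{eq:pairingY}
\av Y_\gamma-\av Y_P=\lim_{n\to\infty}\tr(G_nYG_n\,q).
\end{equation}

\emph{Diagonal blocks.} As in \cite{FLLS}, we use Rumin's method \cite{Rumin}. The operators $q^\pm=\pm G_n^\pm qG_n^\pm$ satisfy $0\leq q^\pm\leq1$ and $\tr(|h|q^\pm)\leq T$. For $S\geq0$, let $m[S]$ be the density of $\sum_ap_aSp_a$. Then $|\tr(Yq^\pm)|\leq\sum_{a,b}\int|g_{ab}|\,m[q^\pm]$, and
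\begin{equation}\label{eq:split}
q^\pm\leq2J_{\sigma_0}q^\pm J_{\sigma_0}+2J_{\sigma_0}^\perp q^\pm J_{\sigma_0}^\perp .
\end{equation}
We have $\|m[J_{\sigma_0}^\perp q^\pm J_{\sigma_0}^\perp]\|_{L^1}\leq CT$. For $S=J_{\sigma_0}q^\pm J_{\sigma_0}$, Lemma~\ref{lem:restriction} gives $m[J_\sigma SJ_\sigma]\leq C\sigma$ for all $\sigma>0$. By the triangle inequality,
\[
T\geq\int_0^\infty\tr(J_\sigma^\perp SJ_\sigma^\perp)\,d\sigma\geq c\int\!\!\int_0^\infty\big(\sqrt{m[S]}-\sqrt{C\sigma}\big)_+^2\,d\sigma\,dx=c'\int m[S]^2 .
\]
Thus $|\tr(Yq^\pm)|\leq C(T^{1/2}+T)$.

\emph{Off-diagonal blocks.} By \eqref{eq:HS}, $|\tr(G_n^+YG_n^-q)|\leq\chi(Y)^{1/2}T^{1/2}$. Only the bound on $\chi(Y)$ is left.

For $V=0$, it follows in Fourier variables from the boundedness of the Lindhard integral,
\[
\sup_{\ell\neq0}\int_{|k|^2<\mu<|k+\ell|^2}\frac{1+|k+\ell|^2}{|k+\ell|^2-|k|^2}\,dk<\infty .
\]
To check this, fix the component of $k$ along $\ell$. The denominator is then a constant $d>0$, the numerator is at most $1+\mu+d$, and the section of the domain has area at most $\pi\min(d,\mu)$. The lemma is proved for $V=0$.

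For general $V$, this special case and \eqref{eq:change} give
\begin{equation}\label{eq:crude}
|\av Y_\gamma-\av Y_{\gamma'}|\leq C\big(1+T_V(\gamma)+T_V(\gamma')\big).
\end{equation}
Let $Z=(\lambda-\lambda')^{-1}G_n^+YG_n^-$. Split the two spectral intervals into four admissible pairs and let $\eta\to0$ in Lemma~\ref{lem:key}. This shows that $\|Z\|\leq C$, uniformly in $n$. If $\theta\|Z\|\leq1/2$, the operators
\[
\gamma_\pm=P\pm\theta(Z+Z^*)+2\theta^2(ZZ^*-Z^*Z)
\]
are states. Indeed, each singular value $s$ of $\theta Z$ produces a $2\times2$ block of trace $1$ and determinant $s^2(1-4s^2)\geq0$. Moreover $T_V(\gamma_\pm)=2\theta^2\chi_n(Y)$, and $\av Y_{\gamma_+}-\av Y_{\gamma_-}=4\theta\chi_n(Y)$ by \eqref{eq:pairingY}. Then \eqref{eq:crude} reads $4\theta\chi_n(Y)\leq C(1+4\theta^2\chi_n(Y))$. A small fixed $\theta$ gives $\chi_n(Y)\leq C$.
\end{proof}

\subsection{Removal of the long plasma waves}\label{sec:gauge}

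Lemma~\ref{lem:key} requires square integrable coefficients, whereas the Coulomb energy controls only the gradient of the excess potential. The following lemma bridges this difference. Let $\Lambda$ be the Fourier projector onto $\{|k|\leq1\}$.

\begin{lemma}\label{lem:gauge}
Let $\gamma(s)$ evolve under the propagator of $h+\psi(s)$, where $\psi$ is bounded and weakly continuous in $\cX$. Suppose that
\[
T_V(\gamma(s))+\|\nabla\psi(s)\|_{L^2}^2\leq r^2\leq M\qquad\text{for all }s .
\]
Then there is a Lipschitz function $s\mapsto\phi(s)\in\cX$, with $\phi=\Lambda\phi$ and $2n_0\Delta\phi=\partial_s\Lambda\rho_\gamma$, such that
\[
\|\nabla\phi\|_{L^2}+\|\psi-\partial_s\phi\|_{H^1}\leq C_Mr,\qquad T_V\big(\rme^{\ri\phi}\gamma\,\rme^{-\ri\phi}\big)\leq C_Mr^2
\]
for almost all $s$. If $\gamma(s)$ commutes with complex conjugation for all $s$, then $\phi=0$.
\end{lemma}

\begin{proof}
\emph{Balance of momentum.} For $\xi\in C_c^\infty(\R^3;\R^3)$, consider the local observables $D_\xi=\frac12(\xi\cdot p+p\cdot\xi)$ and
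\begin{equation}\label{eq:Yxi}
Y_\xi=\ri[h,D_\xi]=\sum_{a,b=1}^3p_a(\partial_a\xi_b+\partial_b\xi_a)p_b-\tfrac12\Delta\dv\xi+V\dv\xi-\ri\sum_{a=1}^3[p_a,\xi_aV].
\end{equation}
Since $\|\xi\|_{L^\infty}\leq C\|\nabla\xi\|_{H^1}$, we have $|Y_\xi|_\infty\leq C\|\nabla\xi\|_{H^4}$. Define the current $j$ by $\int\xi\cdot j=\av{D_\xi}_\gamma$. It vanishes for states that commute with complex conjugation, such as $P$. Lemma~\ref{lem:local} then gives $\|j\|_{H^{-2}}\leq C_Mr$.

Multiplication by an element of $\cX$ is bounded on $H^1$. We can therefore write $\gamma(s)=\sum_k|f_k(s)\rangle\langle f_k(s)|$, where the $f_k$ are $H^1$ solutions of the Schr\"odinger equation. Their local conservation laws can be summed, because the local kinetic energy of $\gamma(s)$ is bounded in $s$. This gives $\partial_s\rho_\gamma=-2\dv j$ and
\[
\frac{d}{ds}\int\xi\cdot j+n_0\int\xi\cdot\nabla\psi=\av{Y_\xi}_\gamma-\int\rho_\gamma\,\xi\cdot\nabla\psi .
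\]
For the stationary state $P$, the same identity shows that $\av{Y_\xi}_P=0$. By Lemma~\ref{lem:local} and \eqref{eq:rhoL2}, the right-hand side is thus at most $C_Mr\|\nabla\xi\|_{H^4}$ in modulus. By duality there is a matrix field $\Sigma$ with
\[
\partial_sj+n_0\nabla\psi=\dv\Sigma,\qquad \|\Sigma\|_{H^{-4}}\leq C_Mr .
\]
Define $\phi=-n_0^{-1}\Lambda\Delta^{-1}\dv j$. Then $\|\nabla\phi\|_{L^2}\leq C_Mr$ and
\[
\psi-\partial_s\phi=(1-\Lambda)\psi+n_0^{-1}\Lambda\Delta^{-1}\dv\dv\Sigma .
\]
This proves all the assertions except the bound on $T_V$.

\emph{Energy in the new gauge.} We claim that
\begin{equation}\label{eq:gaugeT}
T_0\big(\rme^{\ri\phi}\gamma\,\rme^{-\ri\phi}\big)\leq T_0(\gamma)+2\int\nabla\phi\cdot j+\int|\nabla\phi|^2n_\gamma .
\end{equation}
Suppose first that $\phi\in C_c^\infty$. Let $v=\rme^{\ri\phi}-1$, and let $f$ be the indicator function of the Fermi ball. Then
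\[
T_0\big(\rme^{\ri\phi}P_0\rme^{-\ri\phi}\big)=\frac1{(2\pi)^3}\iint|\hat v(\ell)|^2(k^2-\mu)\big(f(k-\ell)-f(k)\big)\,dk\,d\ell=n_0\int|\nabla\phi|^2 .
\]
By \eqref{eq:affine} with $V=0$, equality holds in \eqref{eq:gaugeT} for the finite rank approximations of $\gamma$ used in Lemma~\ref{lem:change}. Lower semicontinuity and \eqref{eq:pairingY} give \eqref{eq:gaugeT} for all $\gamma\in\cK$. Our $\phi$ is a uniform limit of test functions whose gradients converge in $H^2$, so the claim follows.

The gauge transformation does not change the density. By \eqref{eq:change}, we may replace $T_0$ by $T_V$ in \eqref{eq:gaugeT}. Since $\phi=\Lambda\phi$, each term on the right is then at most $C_Mr^2$.
\end{proof}

The same commutator shows that the gas responds to long static waves. The argument is of the type used for sum rules \cite{PN}.

\begin{lemma}\label{lem:coercive}
For real $W\in H^1\cap L^\infty$, one has $\|W\|_{L^2}^2\leq C\big(\chi(W)+\|\nabla W\|^2_{L^2}\big)$.
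\end{lemma}

\begin{proof}
The operators $D_\xi P$ and $WP$ are Hilbert--Schmidt. By cyclicity of the trace,
\[
\int n_P\,\xi\cdot\nabla W=\ri\tr\big(P[D_\xi,W]P\big)=\ri\tr\big(PD_\xi P^\perp WP-PWP^\perp D_\xi P\big).
\]
As $G_n^+Y_\xi G_n^-=\ri(\lambda-\lambda')G_n^+D_\xi G_n^-$, the modulus of the last term is at most $2\chi(Y_\xi)^{1/2}\chi(W)^{1/2}$. With Lemma~\ref{lem:local} and $n_P=n_0+\rho_P$, we obtain
\[
\Big|\int W\dv\xi\Big|\leq C\|\nabla\xi\|_{H^4}\big(\chi(W)^{1/2}+\|\nabla W\|_{L^2}\big).
\]
By density we may take $\xi=\nabla\Delta^{-1}\Lambda W$, which bounds $\|\Lambda W\|_{L^2}$. Finally $\|(1-\Lambda)W\|_{L^2}\leq\|\nabla W\|_{L^2}$.
\end{proof}

\subsection{Construction of the ground state and of the dynamics}\label{sec:props}

For $0<\kappa<1$, let $\Lambda_\kappa$ be the Fourier projector onto $\{\kappa\leq|k|\leq1/\kappa\}$, and set
\[
\cE^\kappa_\nu(\gamma)=T_0(\gamma)+\tfrac12\|\Lambda_\kappa(\rho_\gamma-\nu)\|_\cc^2,\qquad V^\kappa[\gamma,\nu]=|x|^{-1}*\Lambda_\kappa(\rho_\gamma-\nu)\in H^2 .
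\]
By \eqref{eq:rhoL2}, bounds on $\cE_\nu^\kappa(\gamma)$ and $\|\nu\|_{L^2}$ imply a bound on $V^\kappa[\gamma,\nu]$ in $\cX$, uniformly in $\kappa$.

\subsubsection{Proof of Proposition \ref{prop:static}}

By \eqref{eq:weak}, $\cE^\kappa_\nu$ has a minimizer $\gamma^\kappa$, whose energy is at most $\frac12\|\nu\|_\cc^2$. Let $V^\kappa=V^\kappa[\gamma^\kappa,\nu]$. Differentiating along segments shows that $\gamma^\kappa$ minimizes $T_0(\gamma)+\int V^\kappa\rho_\gamma$. Hence $\gamma^\kappa=P_{V^\kappa}$ by Lemma~\ref{lem:change}. This state is stationary and commutes with complex conjugation. Lemma~\ref{lem:gauge}, with $V=0$ and $\psi=V^\kappa$, therefore bounds $V^\kappa$ in $L^2$, and so in $H^2$. The bound is uniform in $\kappa$ and for $\nu$ in bounded sets.

Along a subsequence, $V^\kappa\to V$ weakly in $H^2$ and locally uniformly. Then $h_{V^\kappa}\to h_V$ in the strong resolvent sense. Since $\ker h_V=\{0\}$, we get $P_{V^\kappa}\to P_V$ strongly, and \eqref{eq:weak} gives $-\Delta V=4\pi(\rho_{P_V}-\nu)$. Expanding the Coulomb energy around $\rho_{P_V}$ and using \eqref{eq:change}, we obtain \eqref{eq:excess} with $\gamma_\nu=P_V$. In particular $P_V$ is the unique minimizer.

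Add \eqref{eq:excess} for $(\nu,\gamma_{\nu'})$ and for $(\nu',\gamma_\nu)$. With $d=\rho_{\gamma_\nu}-\rho_{\gamma_{\nu'}}$, this gives
\[
T_{V_\nu}(\gamma_{\nu'})+T_{V_{\nu'}}(\gamma_\nu)+\|d\|_\cc^2\leq\|d\|_\cc\|\nu-\nu'\|_\cc .
\]
The Lipschitz bound on $\nabla V_\nu$ follows, as well as $T_{V_\nu}(\gamma_{\nu'})\leq\|\nu-\nu'\|_\cc^2$. Lemma~\ref{lem:gauge}, with $\cW=\{V_\nu\}$, $\gamma=\gamma_{\nu'}$ and $\psi=V_{\nu'}-V_\nu$, then gives the continuity at $\nu$ with values in $L^2$. Lastly,
\[
E(\nu')\leq\cE_{\nu'}(\gamma_\nu)=E(\nu)-\int V_\nu(\nu'-\nu)+\tfrac12\|\nu'-\nu\|_\cc^2 .
\]
Exchanging $\nu$ and $\nu'$ gives the matching lower bound, and identifies the derivative of $E$. \qed

\subsubsection{Proof of Proposition \ref{prop:exist}}

Here constants may depend on $\eps$ and on the data. Let $t_k=k\delta$. On $[t_k,t_{k+1}]$, we evolve the state with the constant potential $V_k=V^\kappa[\gamma(t_k),\nu(t_k)]$. If there are nuclei, they obey \eqref{eq:Newton} with the same potential. The quantity $T_{V_k}(\gamma)$ is conserved on this interval, and so is $T_0(\gamma)+\int V_k\rho_\gamma$ by \eqref{eq:change}. With $f=\rho_\gamma-\nu$, it follows that
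\[
\cE^\kappa_{\nu(t)}(\gamma(t))=\cE^\kappa_{\nu(t_k)}(\gamma(t_k))-\int_{t_k}^t\!\int V_k\dot\nu+\tfrac12\|\Lambda_\kappa(f(t)-f(t_k))\|_\cc^2 .
\]
Suppose that the energy at time $t_k$, including the kinetic energy of the nuclei, is at most $M$. Then $T_0(\gamma)\leq C_{\kappa,M}$ on the interval. The continuity equation and Lemma~\ref{lem:local} with $V=0$ bound the last term by $C_{\kappa,M}\delta^2$.

For prescribed $\nu$, we have $|\int V_k\dot\nu|\leq C\cE^\kappa_{\nu(t_k)}(\gamma(t_k))^{1/2}$. For nuclei, the integral term is compensated by the change of their kinetic energy. In both cases we can fix $M$ independently of $\kappa$, and then $\delta=\delta(\kappa)\to0$, so that the energy stays below $M$ on $[0,\tau]$ and the sum of the error terms tends to $0$ with $\kappa$.

The potentials are now bounded in $\cX\subset L^\infty$. Hence the states are weakly equicontinuous in time, and the accelerations are bounded. Along a subsequence, the states converge weakly for every $t$, and the positions converge in $C^1$. By \eqref{eq:weak}, the potentials converge for every $t$, weakly in $\cX$ and locally uniformly, to $|x|^{-1}*(\rho_{\gamma(t)}-\nu(t))$. This limit is weakly continuous in $t$, again by \eqref{eq:weak}. The propagators converge strongly, by Duhamel's formula and dominated convergence. Equation \eqref{eq:Newton} passes to the limit, and lower semicontinuity gives \eqref{eq:balance}. \qed

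\subsection{Averaging and the adiabatic limit}\label{sec:limit}

\begin{lemma}\label{lem:average}
Let $\Theta_l\to\infty$. On $[0,\Theta_l]$, let the states $\gamma_l(s)$ solve $\ri\partial_s\gamma_l=[h+Y_l(s),\gamma_l]$, in the sense of matrix elements between $H^2$ functions. Suppose that the $Y_l(s)$ are observables of first order, and that
\[
|Y_l(s)|_3\leq r,\qquad T_V(\gamma_l(s))\leq r^2 .
\]
Suppose that the time averages of $\gamma_l$ converge weakly to $\bar\gamma$. Suppose also that the time averages of the coefficients of $Y_l$ converge weakly in $L^2$ to those of a real multiplication operator $W\in L^2\cap L^\infty$. Then
\[
2\chi(W)+\int W(\rho_{\bar\gamma}-\rho_P)\leq Cr^2\|W\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\bar q=\bar\gamma-P$, and note that $T_V(\bar\gamma)\leq r^2$. Let $(\alpha,\beta)$ be admissible, and let $W'$ be either $W$ or $|W|$. Set $X=\1_\alpha W'\1_\beta$ and $A=A_\eta(W')$. By \eqref{eq:HS} and \eqref{eq:basicHS}, all terms of the equation for $\1_\beta q_l\1_\alpha$ are bounded in $\gS^2$. We may thus pair this equation with $A$. By \eqref{eq:commutator},
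\[
\frac d{ds}\tr(Aq_l)=\eta\tr(Aq_l)-\tr(Xq_l)-\ri\tr\big(A[Y_l,P]\big)-\ri\tr\big([A,Y_l]q_l\big).
\]
The average of the left-hand side tends to $0$. The first three terms on the right are linear, and their averages converge. The fourth is bounded by Lemma~\ref{lem:key}. Hence
\begin{equation}\label{eq:stationary}
\big|\tr(X\bar q)-\eta\tr(A\bar q)+\ri\tr(A[W,P])\big|\leq Cr^2\|W\|_{L^2}.
\end{equation}
As $\eta\to0$, the operator $\eta A$ tends in $\gS^2$ to $\1(\lambda=\lambda')X$, which is zero. In case (b) this follows from \eqref{eq:far}. In case (a), the limit is a compact operator on $\Ran J_{\sigma_0}$ commuting with $h$, and $h$ has no eigenvalue in $I_0$.

\emph{Diagonal blocks.} Take $\alpha=\beta=\pm[1/n,\sigma_0]$ and $W'=|W|$. Then $\1_\beta[W,P]\1_\alpha=0$. With $q^\pm=\pm G_n^\pm\bar qG_n^\pm\geq0$, the limit $\eta\to0$ in \eqref{eq:stationary} gives
\[
\tr\big(|W|J_{\sigma_0}q^\pm J_{\sigma_0}\big)\leq Cr^2\|W\|_{L^2}.
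\]
The same bound holds for $J_{\sigma_0}^\perp q^\pm J_{\sigma_0}^\perp$, because $|W|\leq C\|W\|_{L^2}\av h$ as forms and $\tr(|h|q^\pm)\leq r^2$. By \eqref{eq:split},
\begin{equation}\label{eq:diag}
|\tr(Wq^\pm)|\leq Cr^2\|W\|_{L^2}.
\end{equation}

\emph{Off-diagonal blocks.} Take $\alpha=[1/n,n]$, $\beta=-\alpha$ and $W'=W$. Summing over four admissible pairs, we see that \eqref{eq:stationary} still holds. Now $\1_\beta[W,P]\1_\alpha=-X^*$, so that
\[
\ri\tr(A[W,P])=-\ri\tr(AX^*)\longrightarrow\chi_n(W)\qquad(\eta\to0).
\]
Therefore
\begin{equation}\label{eq:offdiag}
\chi_n(W)+{\rm Re}\tr(G_n^+WG_n^-\bar q)\leq Cr^2\|W\|_{L^2}.
\end{equation}
By \eqref{eq:diag} and \eqref{eq:offdiag}, $2\chi_n(W)+\tr(G_nWG_n\bar q)\leq Cr^2\|W\|_{L^2}$. We let $n\to\infty$ and use \eqref{eq:pairing}.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}

\paragraph{A majorant of the excess energy.}
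Let $\cW=\{V_{\nu(t)}:0\leq t\leq\tau\}$. By Proposition~\ref{prop:static}, this set is bounded in $H^2$ and compact in $L^2$. Let $V^\eps$ be the potential in \eqref{eq:Hartree}, and define
\begin{equation}\label{eq:majorant}
e^\eps(t)=\cE_{\nu^\eps(0)}(\gamma^\eps(0))-E(\nu^\eps(0))-\int_0^t\!\!\int(V^\eps-V_{\nu^\eps})\,\dot\nu^\eps .
\end{equation}
By \eqref{eq:balance} and the formula for the derivative of $E$,
\[
0\leq\cE_{\nu^\eps(t)}(\gamma^\eps(t))-E(\nu^\eps(t))\leq e^\eps(t).
\]
By \eqref{eq:excess}, $|\dot e^\eps|\leq(2e^\eps)^{1/2}\|\dot\nu^\eps\|_\cc$. For small $\eps$, the functions $e^\eps$ are thus bounded and uniformly Lipschitz, with bounds that depend only on $\nu$. Let $e$ be a uniform limit along some sequence $\eps\to0$. Since $\cE_\nu(\gamma)-E(\nu)$ is Lipschitz in $\nu$ at bounded energy, we have $e(0)\leq e_0$. For the same reason, and by Gronwall's lemma, the theorem will follow from
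\begin{equation}\label{eq:Gronwall}
|\dot e(t)|\leq C\|\dot\nu(t)\|_\cc\,e(t)
\end{equation}
at every $t<\tau$ where $e$ is differentiable.

\paragraph{Passage to the fast time.}
Fix such a $t$, and a number $e'\in(e(t),e(t)+1)$. Choose $\delta_l\to0$, and then $\eps_l$ in our sequence, so that $\Theta_l=\delta_l/\eps_l\to\infty$ and $\|e^{\eps_l}-e\|_{L^\infty}=o(\delta_l)$. Let $V=V_{\nu(t)}$. For $0\leq s\leq\Theta_l$, set
\[
\gamma_l(s)=\gamma^{\eps_l}(t+\eps_ls),\qquad \psi_l(s)=V^{\eps_l}(t+\eps_ls)-V .
\]
The state $\gamma_l$ evolves with $h+\psi_l$. Uniformly in $s$, the charge $\nu^{\eps_l}(t+\eps_ls)$ tends to $\nu(t)$ in $\cN$. Hence
\begin{equation}\label{eq:Poisson}
-\Delta\psi_l=4\pi(\rho_{\gamma_l}-\rho_P)+o(1)\quad\text{in }\cN,
\end{equation}
and \eqref{eq:excess} gives $T_V(\gamma_l)+\|\nabla\psi_l\|_{L^2}^2\leq Ce'$ for large $l$. After extraction, the time averages of $\psi_l$ converge weakly in $\cX$ to some $\bar\psi$. The difference quotient of \eqref{eq:majorant} over $[t,t+\delta_l]$ then gives
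\begin{equation}\label{eq:edot}
\dot e(t)=-\int\bar\psi\,\dot\nu(t).
\end{equation}

\paragraph{Change of gauge.}
Let $\phi_l$ be given by Lemma~\ref{lem:gauge}. The state $\tilde\gamma_l=\rme^{\ri\phi_l}\gamma_l\rme^{-\ri\phi_l}$ has the same density as $\gamma_l$. It evolves with $h+Y_l$, where
\[
Y_l=(\psi_l-\partial_s\phi_l)+|\nabla\phi_l|^2+\ri\Delta\phi_l-2\nabla\phi_l\cdot p .
\]
By Lemma~\ref{lem:gauge} and $\phi_l=\Lambda\phi_l$,
\[
|Y_l|_3^2+T_V(\tilde\gamma_l)+\big\||\nabla\phi_l|^2\big\|_{H^2}\leq Ce' .
\]
The averages of $\partial_s\phi_l$ tend to $0$ in $\cX$. Those of $\Delta\phi_l=\partial_s\Lambda\rho_{\gamma_l}/(2n_0)$ tend to $0$ in $L^2$, so those of $\nabla\phi_l$ tend to $0$ weakly in $L^2$. After a further extraction, the averages of $|\nabla\phi_l|^2$ converge weakly to some $b$ with $\|b\|_{H^2}\leq Ce'$, and those of $\tilde\gamma_l$ converge weakly to a state $\bar\gamma$.

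The averages of $Y_l$ therefore converge, as required in Lemma~\ref{lem:average}, to
\[
W=\bar\psi+b\in H^1\cap L^\infty .
\]
Here $\bar\psi\in H^1$ because $\psi_l-\partial_s\phi_l$ is bounded in $H^1$. By \eqref{eq:weak} and \eqref{eq:Poisson}, $-\Delta\bar\psi=4\pi(\rho_{\bar\gamma}-\rho_P)$.

\paragraph{Conclusion.}
We have
\[
\int W(\rho_{\bar\gamma}-\rho_P)=\frac1{4\pi}\int\nabla W\cdot\nabla(W-b)\geq\frac1{8\pi}\big(\|\nabla W\|_{L^2}^2-\|\nabla b\|_{L^2}^2\big).
\]
Let $y^2=\chi(W)+\|\nabla W\|_{L^2}^2$. Lemma~\ref{lem:average} shows that $y$ is finite and that $y^2\leq Ce'\|W\|_{L^2}+Ce'^2$. Lemma~\ref{lem:coercive} gives $\|W\|_{L^2}\leq Cy$. Hence $y\leq Ce'$, and so
\[
\|\nabla\bar\psi\|_{L^2}\leq Ce' .
\]
We insert this in \eqref{eq:edot} and let $e'\downarrow e(t)$, which proves \eqref{eq:Gronwall}. The last assertion of the theorem follows from \eqref{eq:HS} and \eqref{eq:excess}. \qed

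\subsubsection{Proof of Theorem \ref{thm:BO}}

The total energy bounds $\dot R^\eps$ and $\|\nabla V^\eps\|_{L^2}$, and then \eqref{eq:Newton} bounds $\ddot R^\eps$. Every sequence $\eps\to0$ thus has a subsequence along which $R^\eps\to R$ in $C^1$. Then $\nu_{R^\eps}\to\nu_R$ in $C^1([0,\tau];\cN)$, and Theorem~\ref{thm:main} applies with $e_0=0$. It gives $\nabla V^\eps\to\nabla V_{\nu_R}$ in $L^2$, uniformly in time. Therefore
\[
\ddot R^\eps\longrightarrow\int V_{\nu_R}\nabla_R\nu_R=-\nabla_RE(\nu_R)
\]
uniformly. By Proposition~\ref{prop:static}, this force is a Lipschitz function of $R$. The limit equation has a unique solution, and the whole family converges. \qed

\subsection{Extensions and limitations}

\paragraph{Switching from the remote past.}
Let $\nu(t)=\rme^t\nu_*$ for $t\leq0$, with $\nu_*\in\cN$. Start from the free sea $P_0$ at times $t_\eps\to-\infty$, and define $e^\eps$ by \eqref{eq:majorant} with initial time $t_\eps$. The inequality $|\dot e^\eps|\leq(2e^\eps)^{1/2}\|\dot\nu\|_\cc$ gives $e^\eps(t)\leq C\rme^{2t}$. The set $\{V_{\theta\nu_*}:0\leq\theta\leq1\}$ is compact in $L^2$, so \eqref{eq:Gronwall} holds on $(-\infty,0)$ with a single constant. Every limit thus satisfies $e(0)\leq Ce(t)\leq C\rme^{2t}$ for all $t<0$, that is, $e(0)=0$. Adiabatic switching of an impurity of any strength therefore transforms $P_0$ into the ground state $\gamma_{\nu_*}$.

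\paragraph{Different nuclear masses.}
The proofs of Proposition~\ref{prop:exist} and Theorem~\ref{thm:BO} are unchanged if $\ddot R$ is multiplied by a fixed positive mass matrix, with the corresponding kinetic energy.

\paragraph{Questions left open.}
The argument proceeds by compactness and gives no rate in $\eps$. It does not identify the electronic friction expected at the next order. Point nuclei, a periodic background, exchange terms and positive temperatures are not covered. Zero temperature is used in an essential way: it is the reason why spectral information is needed only near the Fermi level.

\end{document}
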